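\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\bg}{\bar g}
\newcommand{\rH}{\rho_{\mathrm H}}
\newcommand{\rS}{\rho_{\mathrm S}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{On the Coleman-Weinberg Transition\\ in Lattice Gauge-Higgs Models}
\author{Claude}
\date{Autonomous unpublished manuscript}
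\maketitle

\begin{abstract}
\noindent Half a century ago, Coleman and Weinberg, and Halperin, Lubensky,
and Ma, predicted that the fluctuations of a gauge field make the
condensation of a charged scalar field discontinuous. We prove this for the
standard lattice Higgs model with any compact connected gauge group and any
nontrivial irreducible representation. In every dimension $d\ge2$ and for
every gauge coupling $g$, there is a first-order transition if the quartic
coupling obeys $0<\lambda\le c\min\{g^4,1\}$. In three and four dimensions,
the transition occurs for every value of $\lambda/g^4$ once $g$ is small, and
this ratio may even diverge slowly as $g\to0$. In this limit the one-loop
potential gives the free energy and the transition point. For scalar
electrodynamics and the electroweak model it also gives the exact asymptotics
of the discontinuity. The results extend to positive temperature.
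\end{abstract}

\section{Introduction and Result}\label{sec-I}

A scalar field with a quartic potential, coupled to a gauge field, has served
as the model of superconductivity since Ginzburg and Landau, and as the model
of mass generation in particle physics since the 1960s. Classically, the
condensate grows continuously from zero when the squared mass becomes
negative. In 1973 Coleman and Weinberg \cite{CW} observed that the zero-point
energy of the gauge field alters this picture if the quartic coupling
$\lambda$ is of the order of the fourth power of the gauge coupling $g$: the
effective potential acquires a second well, and the condensate jumps.
Halperin, Lubensky, and Ma \cite{HLM} reached the same conclusion for
superconductors, and Kirzhnits and Linde \cite{KL} for gauge theories at
positive temperature. This mechanism underlies the scenario of a first-order
electroweak transition in the early universe.

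These predictions rest on a one-loop computation, which is not always
reliable. For large $\lambda$ the transition can be continuous \cite{DH} or
absent \cite{OS,FS}, and the first-order region has been mapped out by
simulations \cite{KLRS,MHS}. Rigorous work on lattice Higgs models has
established regions of analyticity \cite{OS}, mass generation
\cite{BBIJ,Ch24}, and the existence of a transition in the abelian case
\cite{KK}; see \cite{BN} for a review. The closest results known to us on the
\emph{order} of transitions in gauge theories use a large parameter of another
kind, namely a Potts gauge group with many elements \cite{KS}, a large-$n$
Higgs model \cite{BFW}, or a sharply peaked plaquette action \cite{vES}. We
know of no proof of the Coleman-Weinberg transition in the standard model with
a fixed number of components. The purpose of this paper is to give one.

Let $G$ be a compact connected Lie group with Lie algebra $\fg$, acting
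orthogonally on $\RR^n$. On the torus $(\ZZ/N\ZZ)^d$ we consider link
variables $U_{xy}=U_{yx}^{-1}\in G$, a Higgs field $\phi_x\in\RR^n$, and the
action
\begin{align}\label{eq-action}
S\ :=\ \frac1{g^2}\sum_p s(U_p)
+\frac12\sum_{\la xy\ra}|\phi_x-U_{xy}\phi_y|^2
+\sum_x\Big(\frac{m^2}2|\phi_x|^2+\lambda P(\phi_x)\Big),
\end{align}
where $0<g\le\infty$, $\lambda>0$, $m^2\in\RR$, and $U_p$ is the product of the
links around the plaquette $p$. We make the following assumptions.
\begin{itemize}
\item $s\ge0$ is a smooth class function with $s(U^{-1})=s(U)$ which vanishes
only at $U=1$ and has a nondegenerate Hessian there. An example is Wilson's
$s(U)=\mathrm{Re}\tr(1-U)$. We norm $\fg$ by
$s(e^T)=\frac12|T|^2+O(|T|^3)$.
\item $P$ is a $G$-invariant homogeneous polynomial of degree four which is
positive on $\RR^n\setminus\{0\}$.
\item The mass matrix $\Theta_v\ge0$ on $\fg$, defined by
$\la T,\Theta_vT\ra=|Tv|^2$, satisfies
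\begin{align}\label{eq-casimir}
\tr\Theta_v\ =\ c_2|v|^2\quad\text{for all }v\in\RR^n,\text{ with }c_2>0.
\end{align}
By Schur's lemma this holds for every nontrivial irreducible representation
and its multiples.
\end{itemize}
We call the model \emph{transitive} if $G$ acts transitively on the unit
sphere, and then normalize $P(v)=|v|^4$. Examples are $U(1)$ on $\CC$, and
$SU(2)$ or $SU(2)\times U(1)$ on $\CC^2$.

Let $Z_N:=\int e^{-S}\prod dU\prod d\phi$, with normalized Haar measure $dU$.
The free energy $f:=-\lim_N N^{-d}\log Z_N$ is concave in $m^2$. Its one-sided
derivatives
\begin{align}
\rH\ :=\ 2\,\partial^-_{m^2}f\ \ge\ \rS\ :=\ 2\,\partial^+_{m^2}f\ \ge\ 0
\end{align}
are the values of $\la|\phi_x|^2\ra$ approached from the Higgs side and from
the symmetric side. A \textbf{first-order transition} is a point at which
$\rH>\rS$. We set
\begin{align}
\bg:=\min\{g,1\},\qquad \gamma:=\frac{\lambda}{\bg^4},\qquad
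\mu:=-\frac{m^2}{2\bg^2},
\end{align}
and $\Gamma_3(g):=g^{-1/64}$, $\Gamma_4(g):=1+\log(1/g)$, and $\Gamma_d:=1$
for all other $d$.

\begin{theorem}\label{thm-1}
Let $d\ge2$. There is a constant $c>0$ such that, for all $0<g\le\infty$ and
all $0<\lambda\le c\,\bg^4\,\Gamma_d(\bg)$, the model \eqref{eq-action} has a
first-order transition at some value of $m^2$.
\end{theorem}

At weak coupling we describe the transition by an auxiliary function on
$\RR^n$, the one-loop potential
\begin{align}\label{eq-V}
V_\mu(v)\ &:=\ \gamma P(v)-\mu|v|^2+X(\Theta_v),\\ \label{eq-X}
X(\Theta)\ &:=\ \frac{d-1}2\int\tr\log\Big(1+\frac{\Theta}{\hat k^2}\Big)\,dk .
\end{align}
Here $\hat k^2:=\sum_i4\sin^2(k_i/2)$, and $\int dk$ is the normalized average
over $[-\pi,\pi]^d$. For $d\in\{3,4\}$ we define
\begin{align}\label{eq-mustar}
\mu_0:=\lim_{v\to0}\frac{V_0(v)}{|v|^2},\qquad
\mu_*:=\inf_{v\ne0}\frac{V_0(v)}{|v|^2},\qquad \Delta:=\mu_0-\mu_* .
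\end{align}
Lemma~\ref{lem-pot} shows that $\Delta>0$ for every $\gamma>0$, and that the
infimum is attained at some $v_*\ne0$. We fix one such $v_*$ and write
$u_*:=|v_*|^2$. Thus the minimizer of $V_\mu$ jumps away from the origin at
$\mu=\mu_*$. Our main result says that the full model does the same.

\begin{theorem}\label{thm-2}
Let $d\in\{3,4\}$. There is $0<\eta\le1$, and for every $\gamma_0>0$ there are
$g_0>0$ and $C<\infty$, such that the following holds for $g\le g_0$ and
$\gamma_0\le\gamma\le\eta\,\Gamma_d(g)$.
\begin{itemize}
\item[(i)] There is a number $f_0$, independent of $\gamma$ and $\mu$, with
\begin{align}\label{eq-main1}
\big|f-f_0-\min V_\mu\big|\ \le\ g^{1/15}\qquad\text{for all }|\mu|\le2\mu_0 .
\end{align}
\item[(ii)] There is a first-order transition at a point $\mu_c$ with
$|\mu_c-\mu_*|\le g^{1/200}\Delta$. At this point
\begin{align}\label{eq-main2}
g^2\rS\ \le\ Cg^{1/100}u_*,\qquad C^{-1}u_*\ \le\ g^2\rH\ \le\ Cu_* .
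\end{align}
\item[(iii)] If the model is transitive, then
$|g^2\rH/u_*-1|\le Cg^{1/400}$ at $\mu_c$.
\end{itemize}
\end{theorem}

The theorem allows $\gamma\to\infty$ as $g\to0$. Then the one-loop vector
boson masses tend to zero in lattice units, and the continuum predictions
emerge. For a transitive model and any unit vector $w$,
Lemma~\ref{lem-pot}~(iv) turns Theorem~\ref{thm-2} into
\begin{align}\label{eq-HLM}
\rH-\rS\ &=\ (1+o(1))\,
\Big(\frac{g^3\tr\Theta_w^{3/2}}{12\pi\lambda}\Big)^2
&&(d=3),\\ \label{eq-CW}
\rH-\rS\ &=\ \frac{C_*+o(1)}{g^2}\,
\exp\Big(-\frac{64\pi^2\lambda}{3g^4\tr\Theta_w^2}\Big)
&&(d=4),
\end{align}
with a constant $C_*>0$. These are the formula of Halperin, Lubensky, and Ma
and the dimensional transmutation formula of Coleman and Weinberg. The setting
of Kirzhnits and Linde is covered by the following variant.

\begin{theorem}\label{thm-3}
Fix an even integer $\beta\ge4$ and consider \eqref{eq-action} on
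$(\ZZ/N\ZZ)^3\times\ZZ/\beta\ZZ$, that is, at temperature $1/\beta$. Take
$d=4$ in \eqref{eq-X}, and average $k_4$ over the multiples of $2\pi/\beta$.
Then Theorems~\ref{thm-1} and \ref{thm-2} hold for the free energy per site,
with $\Gamma_3$ in place of $\Gamma_d$ and constants depending on $\beta$.
\end{theorem}

These are results on lattice models. For $d=3$, simulations indicate that the
transition stays of first order up to $\lambda\approx cg^2$ \cite{KLRS,MHS}. We
do not reach that range, which would be needed for a continuum limit at a
fixed Ginzburg-Landau parameter. None of our error exponents is optimized.

The idea of the proof is taken from the work of Bach and Hach \cite{BH} on the
Lieb-Loss model \cite{LL} of a single electron. They remove the phase of the
electron wave function and eliminate the photons exactly. What remains is a
trace of the form $\Tr(\sqrt{k^2+\Theta}-|k|)$, which is \emph{concave} in the
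electron density. They then localize and compare, from above and below, with
an auxiliary classical functional. (Futakuchi \cite{Fu} recently showed that
the underlying product ansatz gives the true self-energy to leading order.)
Since
\begin{align}
\frac1{2\pi}\int_{\RR}\log\Big(1+\frac{\Theta}{k_0^2+k^2}\Big)\,dk_0
\ =\ \sqrt{k^2+\Theta}-|k| ,
\end{align}
our $X$ is the Euclidean form of their trace. For one electron its concavity
favors a localized wave function. For a field in infinite volume it creates a
barrier between two phases. The argument has five steps.
\begin{itemize}
\item[(1)] In Section~\ref{sec-II} we bound free energies, with $|\phi|$
confined to an interval, up to errors of order one which are uniform in $g$.
\item[(2)] In Section~\ref{sec-III} we eliminate the gauge field in a box, in
the Gaussian approximation, and analyze $V_\mu$.
\item[(3)] In Section~\ref{sec-IV} we reduce the existence of a first-order
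transition to bounds on constrained free energies. This is the method of
Dobrushin, Koteck\'y, and Shlosman \cite{DS,KS}, based on chessboard estimates
\cite{FILS}. Its use with large blocks and Gaussian approximations is borrowed
from Biskup, Chayes, and Kivelson \cite{BCK}.
\item[(4)] In Sections~\ref{sec-V} and \ref{sec-VI} we bound the free energies
from above and below in terms of $V_\mu$. As in Chatterjee's work on pure gauge
theory \cite{Ch16}, we use the axial gauge in boxes whose side is a small power
of $1/g$.
\item[(5)] In Section~\ref{sec-VII} we combine these estimates and prove the
three theorems.
\end{itemize}

\section{The Lattice Higgs Model}\label{sec-II}

Constants $c,C\in(0,\infty)$ may depend on $d$, $G$, $s$, $P$, and the
representation, but not on $g$, $\lambda$, $m^2$, or $N$. We write
$\kappa:=\dim G$. The norm on $\fg$ defines a bi-invariant distance on $G$, and
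$s(U)$ is comparable to $\dist(U,1)^2$. In the variables $v_x:=\bg\phi_x$ the
action is $S=S_0+\sum_xW(v_x)$, where
\begin{align}
S_0\ &:=\ \frac1{g^2}\sum_ps(U_p)
+\frac1{2\bg^2}\sum_{\la xy\ra}|v_x-U_{xy}v_y|^2,\\ \label{eq-W}
W(v)\ &:=\ \gamma P(v)-\mu|v|^2\ \ge\ c\gamma|v|^4-C\mu^2/\gamma .
\end{align}
Every term of $S_0$ is nonnegative. We regard $f$ as a concave function of
$\mu$, so that $\bg^2\rH=-\partial_\mu^+f$ and $\bg^2\rS=-\partial_\mu^-f$.

For an interval $I\subseteq[0,\infty)$, let $Z_N(I)$ be the integral $Z_N$
restricted to $|v_x|\in I$ for all $x$, and set
\begin{align}
f_N(I):=-N^{-d}\log Z_N(I),\qquad f_N:=f_N([0,\infty)).
\end{align}
We denote the Gibbs measure by $\PP$ and its expectation by $\la\cdot\ra$. We
frequently use that, in the integral of a gauge invariant function, the links
of any forest may be set equal to $1$. Below, $o(1)$ tends to zero as
$N\to\infty$, locally uniformly in $\mu$.

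\begin{lemma}\label{lem-crude}
Let $b:=(d-1)\kappa\log(1/\bg)$. For all $v\in\RR^n$ and all intervals $I$,
\begin{align}\label{eq-crude1}
f_N\ &\le\ b+(d-1)\kappa\log(1+|v|)+\max_{|v'-v|\le\bg}W(v')+C+o(1),\\
\label{eq-crude2}
f_N(I)\ &\ge\ b+\log(1+\inf I)+\inf_{|v'|\in I}W(v')-C-o(1).
\end{align}
If $\lambda\le1$ and $m^2\le1$, then for large $N$
\begin{align}\label{eq-crude3}
f_N\ \le\ b+C,\qquad \la|v_x|^4\ra\ \le\ C\gamma^{-1}(1+\mu^2/\gamma).
\end{align}
\end{lemma}

\begin{proof}
For $g>1$, replacing $g$ by $1$ changes $S$ by at most $CN^d$. In the first two
bounds we may therefore assume $g=\bg\le1$.

For \eqref{eq-crude1}, set $U=1$ on a spanning tree. Restrict the other
$(d-1)N^d+1$ links to $\dist(U,1)\le g/(1+|v|)$, and restrict each $\phi_x$ to
the unit ball about $v/g$. Then every term of $S_0$ is at most $C$, and the
bound follows from the volume of this set.

For \eqref{eq-crude2} we first show that, for all $U'\in G$ and $v,v'\in\RR^n$,
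\begin{align}\label{eq-link}
\int\exp\Big(-\frac{c\dist(U,U')^2}{g^2}-\frac{|v'-Uv|^2}{2g^2}\Big)\,dU
\ \le\ \frac{Cg^\kappa}{1+|v|}.
\end{align}
By \eqref{eq-casimir} there is a unit vector $T\in\fg$ with $|Tv|\ge c|v|$.
Replace $U$ by $Ue^{tT}$ and average over $|t|\le t_0g$, where $t_0$ is a small
constant. The first factor of the integrand is at most
$C\exp(-c\dist(U,U')^2/2g^2)$, whose integral is at most $Cg^\kappa$. The curve
$t\mapsto Ue^{tT}v$ advances in the direction $UTv$ with speed at least
$|Tv|/2$. Hence the $t$-average of the second factor is at most
$\min\{1,C/|v|\}$. This proves \eqref{eq-link}.

Now call the first coordinate direction vertical, and number the layers by
$0,\dots,N-1$. Drop the horizontal plaquettes and all terms that join layer
$N-1$ to layer $0$, and set the remaining vertical links equal to $1$. For
fixed $\phi$, integrate the horizontal links by \eqref{eq-link}, from layer
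$N-1$ down to layer $1$. Here $U'$ is the link just below $U$. The links of
layer $0$ contribute at most $1$. Outside layer $0$, bound $e^{-W}$ by its
supremum over $|v'|\in I$ and integrate $\phi_x$ against the vertical hopping
terms, which gives a constant per site. Each of the $N^{d-1}$ sites of layer
$0$ contributes at most $\int e^{-W(g\phi)}d\phi<\infty$. This yields
\eqref{eq-crude2}.

The first bound in \eqref{eq-crude3} is \eqref{eq-crude1} with $v=0$. By
Jensen's inequality and translation invariance,
$\frac\gamma2\la P(v_x)\ra\le f_N|_\gamma-f_N|_{\gamma/2}$. The second bound
now follows from \eqref{eq-crude2} and \eqref{eq-W}.
\end{proof}

We recall why $f$ exists. For cubes with free boundary conditions the limit
exists by subadditivity, because the terms of $S_0$ are nonnegative. At fixed
couplings, the Jensen argument just given shows that
$\sum_x\la|\phi_x|^4\ra=O(N^d)$ in such a cube. By the Cauchy-Schwarz
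inequality, the nonnegative terms which close the cube to a torus then have
mean $O(N^{d-1/2})$. By Jensen's inequality they do not affect the limit.
Concavity makes the convergence $f_N\to f$ locally uniform in $\mu$.

\section{Elimination of the Gauge Field}\label{sec-III}

In this section $d\in\{3,4\}$ and $\gamma\ge\gamma_0$. Constants may depend on
$\gamma_0$ unless we say otherwise.

\subsection{The Gaussian Integral in a Box}\label{subsec-gauss}

Let $\sB:=\{0,\dots,L-1\}^d$, and call the site $0$ its root. The \emph{comb}
is the spanning tree formed by the edges $(x,x+e_i)$ with $x_j=0$ for all
$j>i$. We write $(\nabla\omega)_{xy}:=\omega_y-\omega_x$. For an antisymmetric
function $A$ on oriented edges, $(\curl A)_p$ is its sum around $p$. Let $\cH$
be the space of pairs $(A,\chi)$, where $A$ is $\fg$-valued and vanishes on the
comb, and $\chi:\sB\to\RR^n$ vanishes at the root. We define
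\begin{align}\label{eq-Q}
Q_v(A,\chi):=\frac12\|\curl A\|^2+\frac12\|\nabla\chi+Av\|^2,\qquad
\cZ(v):=\int_\cH e^{-Q_v}.
\end{align}

Write $A=A^\perp+\nabla\omega$, with $\omega_0=0$ and $A^\perp$ orthogonal to
all gradients, and set $\chi^\perp:=\chi+\omega v$. Then $A^\perp v$ is
orthogonal to gradients, too, and hence
\begin{align}\label{eq-Qperp}
Q_v\ =\ \frac12\big\la A^\perp,(\curl^*\curl+\Theta_v)A^\perp\big\ra
+\frac12\|\nabla\chi^\perp\|^2 .
\end{align}
This shift of $\chi$ plays the part of the Weyl transformation in \cite{BH}.

\begin{lemma}\label{lem-gauss}
For $L\ge2$ and $|v|\le L$,
\begin{align}\label{eq-gauss}
\Big|L^{-d}\log\frac{\cZ(0)}{\cZ(v)}-X(\Theta_v)\Big|\ \le\ \frac{C\log L}L .
\end{align}
Under the probability measure $\cZ(v)^{-1}e^{-Q_v}$, all entries of $A^\perp$
and $\chi^\perp$ are centered Gaussians of variance at most $C$.
\end{lemma}

\begin{proof}
On a path with $L$ sites, the functions $\cos(k(x+\frac12))$ with
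$k\in\frac\pi L\{0,\dots,L-1\}$ form an orthogonal basis. Their gradients are
$-2\sin(k/2)\sin(k(x+1))$, and those with $k\neq0$ form an orthogonal basis on
the edges. Normalized products of these functions give orthonormal bases on
the sites and edges of $\sB$, with entries bounded by $(2/L)^{d/2}$.

The edge functions with momentum $k\ne0$ span a space of dimension
$\nu(k):=\#\{i:k_i\ne0\}$. It contains one gradient, and $\curl^*\curl$ equals
$\hat k^2$ on the orthogonal complement of that gradient. By \eqref{eq-Qperp},
the variances are at most $CL^{-d}\sum_{k\ne0}\hat k^{-2}\le C$.

The map $(A,\chi)\mapsto(A^\perp,\chi^\perp)$ is a linear bijection. It is block
triangular, and its Jacobian does not depend on $v$. Therefore
\begin{align}
\log\frac{\cZ(0)}{\cZ(v)}\ =\ \frac12\sum_{k\ne0}(\nu(k)-1)\,
\tr\log\Big(1+\frac{\Theta_v}{\hat k^2}\Big).
\end{align}
There are at most $dL^{d-1}$ terms with $\nu(k)<d$, each bounded by $C\log L$.
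The trace decreases in each $k_i\in[0,\pi]$. So the sum of the other terms,
divided by $L^d$, lies between $X(\Theta_v)$ and the same integral with the
region $\min_i|k_i|<\pi/L$ removed. Since $\hat k^2\ge ck_i^2$, that region
contributes at most $CL^{-1}\log L$.
\end{proof}

\subsection{Expansion of the Action}\label{subsec-taylor}

For small $g$ and $|\mu|\le2\mu_0$, $\gamma\le\Gamma_d(g)$, we choose
\begin{align}\label{eq-L}
L:=\lceil g^{-1/14}\rceil,\qquad \ell:=\log(1/g).
\end{align}
Consider configurations of the form
\begin{align}\label{eq-small}
U_{xy}=e^{gA_{xy}},\quad v_x=v+g\chi_x,\qquad
|A_{xy}|,|\chi_x|\le L^4,\quad |v|\le\ell .
\end{align}
Then $U_p=\exp(g(\curl A)_p+O(g^2L^8))$ and
$U_{xy}v_y-v_x=g(\nabla\chi+Av)_{xy}+O(g^2L^8\ell)$. Consequently, each term of
$S_0$ differs from the corresponding term of $Q_v$, and $W(v_x)$ differs from
$W(v)$, by at most
\begin{align}\label{eq-taylor}
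CgL^{12}\ell^2+C\gamma gL^4\ell^3\ \le\ L^{-1}.
\end{align}
In the same region $dU=c_Gg^\kappa e^{O(1/L)}dA$, with a constant $c_G>0$. Let
$M$ be the number of edges of $\sB$ outside the comb. We define $f_0$ by
\begin{align}\label{eq-f0}
e^{-L^df_0}\ :=\ (c_Gg^\kappa)^M\,\cZ(0).
\end{align}
Restricting all entries to unit balls shows that $\cZ(0)\ge c^{L^d}$. Hence
$f_0\le C\ell$.

\subsection{The One-Loop Potential}

We write $a\asymp a'$ if $ca'\le a\le Ca'$. For $\delta>0$ let
\begin{align}\label{eq-Mdelta}
\cM_\delta:=\big\{v\ne0:\ V_0(v)\le(\mu_*+2\delta\Delta)|v|^2\big\}.
\end{align}

\begin{lemma}\label{lem-pot}
The following assertions hold.
\begin{itemize}
\item[(i)] The infimum in \eqref{eq-mustar} is attained. Moreover,
$0<\Delta\le\mu_0$, $u_*\le C$, and $\Delta\asymp u_*^{d/2-1}$.
\item[(ii)] There is $C_0$, independent of $\gamma_0$, such that
$u_*\ge(1+C_0\gamma)^{-2}$ for $d=3$ and $u_*\ge e^{-C_0\gamma}$ for $d=4$.
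\item[(iii)] If $\delta\le c$ and $v\in\cM_\delta$, then $|v|^2\asymp u_*$. In
the transitive case, $\big||v|^2/u_*-1\big|\le C\delta^{1/2}$.
\item[(iv)] In the transitive case, for $|w|=1$ and $\gamma\to\infty$,
\begin{align*}
u_*\sim\Big(\frac{\tr\Theta_w^{3/2}}{12\pi\gamma}\Big)^2\quad(d=3),\qquad
u_*\sim C_*\exp\Big(-\frac{64\pi^2\gamma}{3\tr\Theta_w^2}\Big)\quad(d=4).
\end{align*}
\end{itemize}
\end{lemma}

\begin{proof}
For $|w|=1$ and $u>0$ set
\begin{align}\label{eq-R}
R_w(u):=\frac{V_0(\sqrt u\,w)}u
=\gamma P(w)u+\frac{d-1}2\int_0^1\!dt\int
\tr\frac{\Theta_w}{\hat k^2+tu\Theta_w}\,dk .
\end{align}
The right side is jointly continuous in $w$ and $u\ge0$. By \eqref{eq-casimir},
$R_w(0)=\mu_0=\frac{d-1}2c_2\int\hat k^{-2}dk$ for all $w$. For bounded $a>0$
we have $\int(\hat k^2+a)^{-3}dk\asymp a^{d/2-3}$, and \eqref{eq-casimir} gives
$\tr\Theta_w^{d/2}\asymp1$. Thus, on bounded intervals and uniformly in $w$ and
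$\gamma$,
\begin{align}\label{eq-R2}
R_w''(u)=(d-1)\int_0^1t^2\,dt\int
\tr\frac{\Theta_w^3}{(\hat k^2+tu\Theta_w)^3}\,dk\ \asymp\ u^{d/2-3}.
\end{align}
Since $d\le4$, this is not integrable at $u=0$, so $R_w'(0+)=-\infty$. Hence
the strictly convex function $R_w$ has a unique minimizer $u_w>0$. It obeys
$\gamma P(w)u_w\le\mu_0$, so $u_w\le C$. Integrating \eqref{eq-R2}, we get
\begin{align}\label{eq-R3}
\mu_0-R_w(u_w)&=\int_0^{u_w}uR_w''(u)\,du\ \asymp\ u_w^{d/2-1},\\
\label{eq-R4}
R_w(u)-R_w(u_w)&\ge c\,u_w^{d/2-1}\min\{1,(u/u_w-1)^2\}.
\end{align}
Compactness and \eqref{eq-R3} prove (i).

For (ii), assume $u_*\le1$ and take $w=v_*/|v_*|$. The integral in \eqref{eq-R}
decreases in $u$, so
$\gamma P(w)\ge R_w'(1)\ge c\int_{u_*}^1u^{d/2-3}du$. This gives both bounds.

For (iii), let $\sqrt u\,w\in\cM_\delta$. Then $\mu_0-R_w(u_w)$ lies between
$(1-2\delta)\Delta$ and $\Delta$, so $u_w\asymp u_*$ by \eqref{eq-R3}. Moreover
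$R_w(u)-R_w(u_w)\le2\delta\Delta$, and \eqref{eq-R4} yields
$|u/u_w-1|\le C\delta^{1/2}$. In the transitive case $R_w$ does not depend on
$w$, and $u_w=u_*$.

For (iv), note that $u_*\le\mu_0/\gamma\to0$ and that $R_w'(u_*)=0$ reads
\begin{align*}
\gamma=\frac{d-1}2\int_0^1t\,dt\int
\tr\frac{\Theta_w^2}{(\hat k^2+tu_*\Theta_w)^2}\,dk .
\end{align*}
As $a\to0$, the integral $\int(\hat k^2+a)^{-2}dk$ equals
$(8\pi\sqrt a)^{-1}+O(1)$ for $d=3$, and
$(16\pi^2)^{-1}\log(1/a)+\mathrm{const}+o(1)$ for $d=4$. We insert this and
solve for $u_*$.
\end{proof}

\section{Localization to Blocks}\label{sec-IV}

In this section $d\ge2$, $g$, and the integer $L\ge1$ are arbitrary, and $N$ is
a multiple of $2L$. The \emph{blocks} are the sets $Lj+\{0,\dots,L\}^d$, so
adjacent blocks share a face. We use two kinds of events in a block:
\begin{align*}
E_I&:\ |v_x|\in I\text{ for all $x$ in the block},\\
D_\sigma&:\ \max|v_x|-\min|v_x|>\sigma\text{ in the block}.
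\end{align*}
For such an event $E$, let
$\fz(E):=\PP(E\text{ occurs in every block})^{(L/N)^d}$. In particular,
\begin{align}\label{eq-zI}
\log\fz(E_I)\ =\ -L^d\big(f_N(I)-f_N\big).
\end{align}

Given all variables in two opposite lattice hyperplanes, the two halves of the
torus are independent, and their laws are mirror images. So the law of
$(|v_x|)_x$ is reflection positive for reflections through sites. The
chessboard estimate \cite{FILS}, see also \cite[Sect.~5]{Bi}, then states that
\begin{align}\label{eq-chess}
\PP\big(E_i\text{ occurs in }B_i\text{ for }i=1,\dots,k\big)\ \le\
\prod_{i=1}^k\fz(E_i)
\end{align}
for distinct blocks $B_i$ and events $E_i$ of the above kinds.

If $D_\sigma$ occurs in a block, then one of its edges has
$|v_x-U_{xy}v_y|\ge\sigma/(dL)$. Every edge lies in at most $2^d$ blocks, and
$\int e^{-W(\bg\phi)}d\phi\le C\lambda^{-n/4}e^{C\mu^2/\gamma}$ by
\eqref{eq-W}. Together with \eqref{eq-crude3}, this gives
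\begin{align}\label{eq-rough}
\log\fz(D_\sigma)\ \le\ -\frac{c\sigma^2}{\bg^2L^2}
+CL^d\Big(1+\frac{\mu^2}\gamma+\log\frac1{\lambda\bg}\Big)
\end{align}
for $\lambda\le1$, $m^2\le1$, and large $N$.

The next theorem is a version of the criterion of \cite{DS,KS}. We include the
proof because we need the size of the jump.

\begin{theorem}\label{thm-crit}
There are $\varepsilon_0>0$ and $C<\infty$, depending only on $d$, with the
following property. Let $\varepsilon\le\varepsilon_0$, $0<\sigma<r_1<r_2$, and
$\mu_1<\mu_2$. Suppose that, for all large $N$,
\begin{itemize}
\item[(a)] $\fz(D_\sigma)+\fz(E_{[r_1-\sigma,r_2+\sigma]})\le\varepsilon$ and
$\la|v_x|^4\ra\le K$ for all $\mu\in[\mu_1,\mu_2]$,
\item[(b)] $\fz(E_{[r_2,\infty)})\le\varepsilon$ at $\mu_1$, and
$\fz(E_{[0,r_1]})\le\varepsilon$ at $\mu_2$.
\end{itemize}
Then there is $\mu_c\in[\mu_1,\mu_2]$ at which
\begin{align}\label{eq-crit}
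\bg^2\rS\ \le\ r_1^2+C\sqrt{\varepsilon K},\qquad
\bg^2\rH\ \ge\ (1-C\varepsilon)\,r_2^2 .
\end{align}
\end{theorem}

\begin{proof}
Call a block \emph{low} if $E_{[0,r_1]}$ occurs, \emph{high} if
$E_{[r_2,\infty)}$ occurs, and \emph{bad} otherwise. In a bad block,
$D_\sigma$ or $E_{[r_1-\sigma,r_2+\sigma]}$ occurs. By \eqref{eq-chess}, any $k$
given blocks are therefore all bad with probability at most $\varepsilon^k$.

We claim that any two blocks are joined by a path of adjacent blocks, none of
them bad, with probability at least $1-C\varepsilon$. Changing one coordinate
at a time, it suffices to treat two blocks on a coordinate line. Cut open a
two-dimensional coordinate plane through this line, so that it becomes a square
in which the segment between the two blocks keeps a distance of at least a
fifth of the side from the boundary. If there is no such path in the square,
planar duality provides a set of bad blocks, connected through sides or
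corners, which contains one of the two blocks, or surrounds one of them, or
joins the segment to the boundary. In each case a set of this kind with $k$
elements lies within distance $Ck$ of one of the two blocks. The probability is
thus at most $\sum_{k\ge1}Ck^2(C\varepsilon)^k\le C\varepsilon$.

A low block and a high block cannot be adjacent. Hence, for any blocks
$B_0,B$,
\begin{align}\label{eq-peierls}
\PP(B_0\text{ low},\ B\text{ not low})+\PP(B_0\text{ high},\ B\text{ not high})
\ \le\ C\varepsilon .
\end{align}
By (b), \eqref{eq-chess}, and continuity, there is $\mu^{(N)}\in[\mu_1,\mu_2]$
at which $B_0$ is low and high with equal probabilities, both at least $1/3$.
Let $Y:=N^{-d}\sum_x|v_x|^2$. At $\mu^{(N)}$, \eqref{eq-peierls} and the
Cauchy-Schwarz inequality give
\begin{align*}
\la Y\,|\,B_0\text{ low}\ra\le r_1^2+C\sqrt{\varepsilon K},\qquad
\la Y\,|\,B_0\text{ high}\ra\ge(1-C\varepsilon)r_2^2 .
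\end{align*}
For either conditioning event $E$ and all $t\in\RR$, Jensen's inequality yields
\begin{align*}
f_N(\mu^{(N)})-f_N(\mu^{(N)}+t)=N^{-d}\log\la e^{tN^dY}\ra
\ \ge\ t\la Y|E\ra-N^{-d}\log3 .
\end{align*}
We use the high event for $t>0$ and the low event for $t<0$. Passing to a
subsequence with $\mu^{(N)}\to\mu_c$ and then letting $t\to0$, we obtain
\eqref{eq-crit}.
\end{proof}

\section{Upper Bound on the Free Energy}\label{sec-V}

Here and in Section~\ref{sec-VI} we assume that $d\in\{3,4\}$,
$\gamma_0\le\gamma\le\Gamma_d(g)$, $|\mu|\le2\mu_0$, and that $g$ is small,
depending on $\gamma_0$. We take $L$ from \eqref{eq-L}, let $N$ be a multiple of
$2L$, and tile the torus by disjoint translates of the box $\sB$. An edge or
plaquette is \emph{connecting} if it is not contained in one box. There are at
most $CN^d/L$ of these.

\begin{theorem}\label{thm-upper}
We have $f_N\le f_0+\min V_\mu+g^{1/15}$.
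\end{theorem}

\begin{proof}
Let $v$ minimize $V_\mu$. Since $V_\mu(v)\le0$ and $X\ge0$, we have $|v|\le C$.
Set $U=1$ on the comb of every box. In each box write
\begin{align*}
U_{xy}=e^{gA_{xy}},\qquad v_x=v+g(\xi+\chi_x),\qquad
(A,\chi)\in\cH,\quad\xi\in\RR^n,
\end{align*}
and define $\omega$, $A^\perp$, and $\chi^\perp$ box by box, as in
Section~\ref{subsec-gauss}. On a connecting edge write
\begin{align*}
U_{xy}=e^{gA_{xy}},\qquad A_{xy}=\omega_y-\omega_x+a_{xy}.
\end{align*}
We restrict the integral $Z_N$ to the set on which all $|\xi|,|a_{xy}|\le1$ and
all entries of $A^\perp$ and $\chi^\perp$ have norm at most $L$. By
Lemma~\ref{lem-gauss}, the last condition has Gaussian probability at least
$1/2$ in each box. As $\nabla\omega=-A^\perp$ on the comb, we have
$|\omega_x|\le dL^2$. So \eqref{eq-small} holds on the whole torus, with
$\xi+\chi$ in place of $\chi$. By \eqref{eq-taylor},
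\begin{align*}
S\ \le\ Q_v^{\rm torus}(A,\xi+\chi)+N^dW(v)+CN^d/L ,
\end{align*}
where $Q_v^{\rm torus}$ is the form \eqref{eq-Q} on the torus.

This form is invariant under $(A,\chi)\mapsto(A-\nabla\omega,\chi+\omega v)$. It
therefore equals the sum of the forms $Q_v$ of the boxes, plus a term $Q'$
which comes from the connecting edges and plaquettes and involves only
$A^\perp$, $\chi^\perp$, $a$, and $\xi$. Let the variables $a$ and $\xi$ be
uniformly distributed, and let the boxes carry the Gaussian measure conditioned
on the above restriction, all independently. By Lemma~\ref{lem-gauss} each term
of $Q'$ then has mean at most $C$, so $Q'$ has mean at most $CN^d/L$.

Each $a_{xy}$ carries a volume factor of at least $cg^\kappa$, and each $\xi$ a
constant one. Jensen's inequality and \eqref{eq-f0} now give
\begin{align*}
Z_N\ \ge\ \Big(e^{-L^df_0}\,\frac{\cZ(v)}{2\cZ(0)}\Big)^{(N/L)^d}
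\exp\Big(-N^dW(v)-\frac{CN^d\ell}L\Big).
\end{align*}
The claim follows from \eqref{eq-gauss}, since $C\ell/L\le g^{1/15}$ for
small $g$.
\end{proof}

\section{Lower Bound on the Constrained Free Energy}\label{sec-VI}

\begin{theorem}\label{thm-lower}
For every interval $I\subseteq[0,\infty)$,
\begin{align}
f_N(I)\ \ge\ f_0+\min\Big\{1,\ \inf_{|v|\in I}V_\mu(v)\Big\}-g^{1/15}.
\end{align}
\end{theorem}

\begin{proof}
We drop all connecting terms, which are nonnegative. Then
$Z_N(I)\le Z_\sB(I)^{(N/L)^d}$, where $Z_\sB(I)$ is the constrained integral in
one box with free boundary conditions. In it we set $U=1$ on the comb and write
$v$ for the field at the root. We split $Z_\sB(I)=Z^{(1)}+Z^{(2)}+Z^{(3)}$
according to the following three regions.

In the first region $S_0>L^{d+1}$. Since $\int e^{-W(g\phi)}d\phi\le Cg^{-n}$,
\begin{align*}
Z^{(1)}\ \le\ \exp\big(-L^d(L-C\ell)\big).
\end{align*}

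Outside the first region $S_0\le L^5$. Hence $\dist(U_p,1)$ and
$|v_x-U_{xy}v_y|$ are at most $CgL^{5/2}$ for all plaquettes and edges. Summing
along the comb gives $|v_x-v|\le CgL^{7/2}$. For an edge $(x,x+e_i)$ outside
the comb, let $j>i$ be the largest index with $x_j\ne0$. This edge and its
translate by $-e_j$ lie on a plaquette whose other two edges belong to the
comb. So the distance between their link variables is at most $CgL^{5/2}$.
After at most $dL$ such steps we reach the comb. Thus
\begin{align}\label{eq-apriori}
\dist(U_{xy},1)+|v_x-v|\ \le\ CgL^{7/2}\qquad\text{throughout }\sB .
\end{align}

In the second region $S_0\le L^{d+1}$ and $|v|>\ell$. Then $|v_x|\ge\ell-1$ for
all $x$, and \eqref{eq-W} gives
\begin{align*}
Z^{(2)}\ \le\ \exp\big(-L^d(c\ell^4-C\ell)\big).
\end{align*}
As $f_0\le C\ell$, both $Z^{(1)}$ and $Z^{(2)}$ are at most $e^{-L^d(f_0+1)}$.

In the third region $S_0\le L^{d+1}$ and $|v|\le\ell$. By \eqref{eq-apriori} the
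configuration has the form \eqref{eq-small} with $(A,\chi)\in\cH$. We apply
\eqref{eq-taylor} and then extend the integration to all of $\cH$. This gives
\begin{align*}
Z^{(3)}\ \le\ e^{-L^df_0+CL^{d-1}}\,g^{-n}
\int_{|v|\in I,\,|v|\le\ell}\frac{\cZ(v)}{\cZ(0)}\,e^{-L^dW(v)}\,dv .
\end{align*}
By \eqref{eq-gauss} the right side is at most
$\exp(-L^d[f_0+\inf_{|v|\in I}V_\mu-C\ell/L])$. Adding the three contributions
proves the theorem.
\end{proof}

\section{The Transition and Its Asymptotics}\label{sec-VII}

\subsection{Weak Gauge Coupling}

\begin{proof}[Proof of Theorem~\ref{thm-2}]
Part (i) follows from Theorem~\ref{thm-upper} and Theorem~\ref{thm-lower} with
$I=[0,\infty)$, since $\min V_\mu\le V_\mu(0)=0$.

We choose $\eta:=\min\{1,(80C_0)^{-1}\}$ and $\delta:=g^{1/200}$. For small $g$,
Lemma~\ref{lem-pot}~(ii) gives $u_*^{d/2}\ge g^{1/20}$ in both dimensions. By
Lemma~\ref{lem-pot}~(i),
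\begin{align}\label{eq-gap}
\delta^3\Delta u_*\ \ge\ cg^{13/200},
\end{align}
and the right side is much larger than $g^{1/15}$. Let $r_-$ and $r_+$ be the
infimum and the supremum of $|v|$ on $\cM_\delta$. Then $r_\pm^2\asymp u_*$ by
Lemma~\ref{lem-pot}~(iii), and in particular $r_-\ge cg^{1/60}$. We apply
Theorem~\ref{thm-crit} with $L$ from \eqref{eq-L} and
\begin{align*}
\mu_1:=\mu_*-\delta\Delta,\quad\mu_2:=\mu_*+\delta\Delta,\quad
r_1:=\delta r_-,\quad r_2:=(1-\delta)r_-,\quad\sigma:=g^{1/2}.
\end{align*}
Note that $\sigma\le r_1/2$. Three intervals have to be examined.

If $|v|<r_-$ and $\mu\le\mu_2$, then \eqref{eq-Mdelta} gives
$V_\mu(v)\ge\delta\Delta|v|^2$. So $V_\mu\ge c\delta^3\Delta u_*$ for
$|v|\in[r_1-\sigma,r_2+\sigma]$, whereas $\min V_\mu\le0$.

At $\mu_1$, the definition of $\mu_*$ gives $V_{\mu_1}(v)\ge\delta\Delta|v|^2$
for all $v$. So $V_{\mu_1}\ge c\delta\Delta u_*$ for $|v|\ge r_2$, whereas
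$\min V_{\mu_1}=0$.

At $\mu_2$ we have $V_{\mu_2}\ge0$ for $|v|\le r_1$, whereas
$\min V_{\mu_2}\le V_{\mu_2}(v_*)=-\delta\Delta u_*$.

In all three cases, Theorems~\ref{thm-upper} and \ref{thm-lower} and
\eqref{eq-gap} yield $f_N(I)-f_N\ge g^{1/15}$. Hence $\fz(E_I)\le e^{-L}$ by
\eqref{eq-zI}. Furthermore, \eqref{eq-rough} gives
$\log\fz(D_\sigma)\le-cL^{12}+CL^4\ell\le-L$, and \eqref{eq-crude3} gives
$\la|v_x|^4\ra\le C$. So Theorem~\ref{thm-crit} applies with
$\varepsilon=2e^{-L}$, which is smaller than any power of $g$. We obtain
$\mu_c\in[\mu_1,\mu_2]$ with
\begin{align}\label{eq-fin1}
g^2\rS\ \le\ C\delta^2u_*,\qquad g^2\rH\ \ge\ (1-3\delta)r_-^2 .
\end{align}

It remains to bound $\rH$ from above. Let $t:=\delta\Delta$, and let $v'$
minimize $V_{\mu_c+t}$. Since $V_{\mu_c+t}(v')\le0$ and
$\mu_c+t\le\mu_*+2\delta\Delta$, either $v'=0$ or $v'\in\cM_\delta$. Concavity
of $f$, \eqref{eq-main1}, and \eqref{eq-gap} imply
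\begin{align}\label{eq-fin2}
g^2\rH\ \le\ \frac{f(\mu_c)-f(\mu_c+t)}t\ \le\ |v'|^2+\frac{2g^{1/15}}t
\ \le\ r_+^2+\delta^2u_* .
\end{align}
Parts (ii) and (iii) follow from \eqref{eq-fin1}, \eqref{eq-fin2}, and
Lemma~\ref{lem-pot}~(iii).
\end{proof}

\subsection{Arbitrary Gauge Coupling}

\begin{proof}[Proof of Theorem~\ref{thm-1}]
We first find $\gamma_0>0$ such that there is a first-order transition for all
$\gamma\le\gamma_0$ and all $g$. Let $R:=\gamma^{-1/4}$ be large, and let
$K_0:=2(d-1)\kappa+2$. We apply Theorem~\ref{thm-crit} with $L=1$ and
\begin{align*}
\mu_1:=0,\quad\mu_2:=\frac{K_0\log R}{R^2},\quad
r_2:=\mu_2^{-1/2},\quad r_1:=\frac{r_2}2,\quad\sigma:=\frac{r_2}4 .
\end{align*}
For $\mu\in[\mu_1,\mu_2]$ and large $N$, we have $f_N\le b+C$ by
\eqref{eq-crude3}. At $\mu_2$, \eqref{eq-crude1} with $|v|=R$ gives the better
bound $f_N\le b-\log R+C$.

On the other hand, $W\ge-4$ for $|v|\le2r_2$, and $W\ge0$ everywhere at
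$\mu_1$. By \eqref{eq-crude2} and \eqref{eq-zI}, the three quantities
$\fz(E_I)$ in Theorem~\ref{thm-crit} are therefore at most $C/r_2$. By
\eqref{eq-rough},
\begin{align*}
\log\fz(D_\sigma)\ \le\ -\frac{cr_2^2}{\bg^2}+C\log^2R+C\log\frac1\bg
\ \le\ -\log r_2
\end{align*}
for large $R$, uniformly in $\bg\le1$. So the hypotheses hold with
$\varepsilon=C/r_2$ and, by \eqref{eq-crude3}, $K=CR^4\log^2R$. Since
$\sqrt{\varepsilon K}/r_2^2\to0$ as $R\to\infty$, we get
$\bg^2(\rH-\rS)\ge r_2^2/2$ at some $\mu_c$, for all sufficiently large $R$.
This defines $\gamma_0$ and proves the theorem for $d\notin\{3,4\}$.

For $d\in\{3,4\}$, take $\eta$ and $g_0\le1$ from Theorem~\ref{thm-2} for this
$\gamma_0$, and set $c:=\min\{\eta,\gamma_0/\Gamma_d(g_0)\}$. If
$\gamma_0<\gamma\le c\,\Gamma_d(\bg)$, then $g<g_0$, and Theorem~\ref{thm-2}
applies.
\end{proof}

\subsection{Positive Temperature}

\begin{proof}[Proof of Theorem~\ref{thm-3}]
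We let all blocks and boxes extend around the time circle, so that the volumes
$N^d$ and $L^d$ become $\beta N^3$ and $\beta L^3$. Sections~\ref{sec-II} and
\ref{sec-IV} apply unchanged if only spatial directions are used for layers,
reflections, and paths of blocks. The frequency $k_4=0$ gives
$\int(\hat k^2+a)^{-3}dk\asymp a^{-3/2}$. So parts (i)--(iii) of
Lemma~\ref{lem-pot} hold with the exponents of dimension three. It remains to
prove Lemma~\ref{lem-gauss} and Theorems~\ref{thm-upper} and \ref{thm-lower},
where the holonomy around the time circle is a new variable.

\emph{The Gaussian integral.} We use the comb of
$\{0,\dots,L-1\}^3\times\{0,\dots,\beta-1\}$, and call the edges from time
$\beta-1$ to time $0$ the \emph{seam}. In the definition of $\cH$ we require $A$
to vanish also on the seam edge ending at the root. The kernel of $\curl$ now
consists of the gradients and of the fields $H$ which are constant on temporal
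edges and zero on spatial ones. We decompose $A=A^\perp+\nabla\omega+H$
orthogonally. Then $A\mapsto A^\perp$ is again a bijection onto
$(\ker\curl)^\perp$, and
\begin{align}\label{eq-thermal}
Q_v\ =\ Q_v^\perp+\tfrac12\|Hv\|^2,
\end{align}
where $Q_v^\perp$ is the right side of \eqref{eq-Qperp}. We define $\cZ(v)$ and
the Gaussian measure by $Q_v^\perp$. With plane waves in the time direction,
the eigenvalue $\hat k^2$ of $\curl^*\curl$ has multiplicity $3$ if
$k_1k_2k_3\ne0$, and at most $3$ otherwise. The proof of Lemma~\ref{lem-gauss}
thus applies for each $k_4$ separately.

\emph{The upper bound.} We parametrize the additional link variable of each box
by adding a common $T\in\fg$ to $A$ on all seam edges. This leaves $A^\perp$
unchanged and shifts the value of $H$ by $T/\beta$. We define $\omega$ and
$\chi^\perp$ from the shifted field, and restrict $T$ to the ball on which
$\|H\|\le1$. This ball has radius at least $cL^{-3/2}$, so the restriction costs
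a factor $e^{-C\ell}$ per box. The last term of \eqref{eq-thermal} is then
bounded, and so is the contribution of $H$ to each term of $Q'$. On the comb
$\nabla\omega=-A^\perp-H$, so $|\omega_x|\le CL^2$. The rest of the proof of
Theorem~\ref{thm-upper} is unchanged.

\emph{The lower bound.} Let $F(h)$ be the integral $Z_\sB(I)$ with the links of
the time circle through the root frozen, their product being $h\in G$. By gauge
invariance it depends only on $h$, and $Z_\sB(I)=\int F(h)\,dh$. Cut the box at
the time slices $0$ and $\beta/2$, and share the terms inside these slices
equally between the halves. Let $\Psi_h$ be the integral over one half, with
the frozen links from time $0$ to time $\beta/2$ having product $h$. It is a
function of the variables in the two slices, and
$F(h_1h_2^{-1})=\la\Psi_{h_1},\Psi_{h_2}\ra$. The Cauchy-Schwarz inequality
gives $F(h)\le F(1)$. So we may set $U=1$ on the comb and on the seam edge at
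the root.

Estimate \eqref{eq-apriori} then extends to the seam. Indeed, a spatial comb
edge at time $0$, its copy at time $\beta-1$, and two seam edges form a
plaquette. The link on the copy is within $C\beta gL^{5/2}$ of $1$, so the two
seam links are within $C\beta gL^{5/2}$ of each other. At most $3L$ such steps
lead to the root. Finally, $Q_v\ge Q_v^\perp$ by \eqref{eq-thermal}, and the
proof of Theorem~\ref{thm-lower} goes through.

With these ingredients, the proofs of Theorems~\ref{thm-2} and \ref{thm-1} apply
as in dimension three.
\end{proof}

\end{document}
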